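\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lmm}{Lemma}
\newtheorem{dfn}{Definition}
\newtheorem{prp}{Proposition}
\newtheorem{cor}{Corollary}

\newcommand{\C}{{\bf C}}
\newcommand{\End}{{\rm End}}
\newcommand{\Ad}{{\rm Ad}}
\newcommand{\Sing}{{\rm Sing}}
\newcommand{\ant}{{\rm ant}}
\newcommand{\aff}{{\rm aff}}

\begin{document}

\title{IRREDUCIBLE MEROMORPHIC BRAIDINGS HAVE GENUS AT MOST ONE}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

We prove that every irreducible meromorphic solution of the quantum
Yang--Baxter equation
\begin{equation}\label{ybe}
R_{12}(u-v)R_{13}(u)R_{23}(v)=R_{23}(v)R_{13}(u)R_{12}(u-v)
\end{equation}
can be expressed, up to a scalar factor, through rational functions,
exponentials and Weierstrass functions. Here $R(u)$ acts on $V\otimes V$,
where $V$ has any finite dimension. Irreducibility means that the
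representation $V(u)\otimes V(v)$ defined by $R$ is simple for at least one
pair $(u,v)$. No quantum group or classical limit is given, and nothing is
assumed about the behaviour of $R$ at $u=0$ or at infinity.

We also show that if $V$ is simple, then irreducibility follows from a
condition on the poles of $R$. Under this condition there is a tensor product
theorem. For every simple representation $M$ the product $V(u)\otimes M$ is
simple, and its braiding is invertible, unless $u$ lies in one of finitely
many cosets of discrete subgroups of $\C$. The subgroups depend only on $R$.

Solutions of (\ref{ybe}) arise as braidings in the meromorphic braided
categories of Soibelman [So1]. The basic example is the category of
finite-dimensional modules over a quantum affine algebra, where the braiding
is meromorphic by a theorem of Kazhdan and Soibelman [KS]. In [So2] its
singularities are located for quantum affine $sl(2)$ by means of the tensor
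product theorem of [ChP], and this is used to put a subcategory on an elliptic
curve. The general definition allows any complex Lie group of spectral
parameters. One would like to know which groups really occur, and in
particular whether an abelian variety of higher dimension can carry an
interesting braiding. One would also like to know whether the familiar
behaviour of tensor products is special to quantum groups or is forced by
(\ref{ybe}).

For the classical Yang--Baxter equation, Belavin and Drinfeld [BD] proved that
a nondegenerate solution with values in a simple Lie algebra is equivalent to
a rational, trigonometric or elliptic one (see [Ab] for another proof). Much
less has been published about the quantum equation. The case $\dim V=2$ was
studied by Krichever [Kr] and, including non-regular solutions, by de Leeuw
and Posch [LP]. Maillard [Ma] used inversion relations to argue that spectral
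curves should generally have genus $0$ or $1$. Sanatani, Shiraishi and Ishii
[SSI] continued regular solutions, those for which $R(0)$ is the flip, to the
whole plane. We know of no published theorem which determines, for arbitrary
$\dim V$, the functions that can occur in an irreducible solution.

Like [BD], we use an addition theorem to move $R$ to a commutative algebraic
group. This part of the argument is classical in spirit, compare [Ri]. The new
ingredient is Theorem 4. We regard a submodule of a tensor product
$T\otimes U$ as a representation of a Kronecker quiver. It is semistable if
$T$ is simple. Since the moduli space of semistable representations is
projective, the singularities of the part of $T$ which interacts with $U$
cannot move when $T$ varies.

Section 2 contains the definitions and the precise statements. Section 3 gives
examples, which are not used in the proofs. In Section 4 we prove the theorems
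and state a question that we leave open.

\section{Modules over an $R$-matrix}

\subsection{}

All vector spaces are complex and finite-dimensional. We fix a space $V$ of
dimension $N\ge 2$. The flip of two tensor factors is denoted by $P$. Identity
maps are usually omitted from tensor products of operators.

The group $G$ of spectral parameters will be either the Lie group $\C$ or a
connected commutative algebraic group, written additively. A {\it function} on
$G$ or $G\times G$ is meromorphic in the first case and rational in the
second. A subset is {\it thin} if it lies in a proper closed analytic
(respectively algebraic) subset. A property holds at a {\it general} point if
it holds outside a thin subset.

\begin{dfn}
A solution on $G$ is a function $R$ with values in $\End(V\otimes V)$ which
satisfies (\ref{ybe}) and is invertible at a general point. A module over $R$
is a space $M$ together with a function $L=L_M$ on $G$ with values in
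$\End(V\otimes M)$, invertible at a general point, such that
\begin{equation}\label{rll}
R_{12}(w-w')L_{13}(w)L_{23}(w')=L_{23}(w')L_{13}(w)R_{12}(w-w').
\end{equation}
\end{dfn}

An operator on $V\otimes M$ is an $N\times N$ matrix over $\End\, M$. The
elements of this matrix will be called its {\it coefficients}. Submodules and
morphisms are defined with respect to the coefficients of all $L_M(w)$. They
do not change under a common rescaling of the $L_M$ by a scalar function, and
the submodules of $M$ do not change when $L_M$ alone is rescaled. Tensor
products and shifts by $x\in G$ are defined by
$$
L_{T\otimes U}(w)=L_U(w)L_T(w),\qquad L_{M(x)}(w)=L_M(w-x).
$$
The space $V$ is a module with $L_V=R$. Note that a subspace
$S\subset T\otimes U$ is a submodule if and only if
\begin{equation}\label{sub}
L_T(w)(V\otimes S)=L_U(w)^{-1}(V\otimes S)\quad\mbox{for general } w.
\end{equation}

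\begin{lmm}
Let $T,U,M$ be non-zero modules.

a) A subspace $T'\otimes U$ (respectively $T\otimes U'$) is a submodule of
$T\otimes U$ if and only if $T'$ (respectively $U'$) is a submodule.

b) Suppose that a scalar multiple $fL_M$ is holomorphic at $x$ with value $r$.
Then $Pr:V(x)\otimes M\to M\otimes V(x)$ is a morphism.

c) Suppose that $T(x_0)\otimes U(y_0)$ is simple. Then there are finitely many
points $w_i$ such that the coefficients of the operators
$L_U(w_i-y)L_T(w_i-x)$ generate $\End(T\otimes U)$ for general $(x,y)$, and
also for $y=y_0$ and general $x$. In particular $T(x)\otimes U$ is simple for
general $x$.
\end{lmm}

{\it Proof}. Part a) follows from (\ref{sub}), because $L_U$ preserves
$V\otimes T'\otimes U$ and $L_T$ preserves $V\otimes T\otimes U'$. To get b),
multiply (\ref{rll}) by $f(w')$ and put $w'=x$. For c), Burnside's theorem
gives general points $w_i$ and monomials in the coefficients which form a
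basis of $\End(T\otimes U)$ at $(x_0,y_0)$. The determinant of this system of
monomials is a function of $(x,y)$, holomorphic and non-zero at $(x_0,y_0)$.
Finally, $T(x)\otimes U(y_0)$ and $T(x-y_0)\otimes U$ have the same
submodules. Q.E.D.

\vspace{2mm}

By b), the function $PL_M$ is a meromorphic braiding between $V$ and $M$. Let
$\Sing(M)$ be the set of points at which no scalar multiple of $L_M$ is
holomorphic and invertible. Locally we can rescale $L_M$ so that its entries
are holomorphic and have no common factor. Then $\Sing(M)$ is the zero set of
the determinant, so it is a divisor. At a general point $x$ of any of its
components the value $r$ is neither zero nor invertible. Hence {\it
$V(x)\otimes M$ is not simple at such a point}.

For $b\in\End\, M$ we put
$$
\Ad_M(w)b=L_M(w)(1\otimes b)L_M(w)^{-1}.
$$
This function is holomorphic outside $\Sing(M)$. A unital subalgebra
$B\subset\End\, M$ is called {\it invariant} if
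$\Ad_M(w)B\subset\End\, V\otimes B$ for all $w$.

\begin{dfn}
A module $T$ is nondegenerate if it is simple and $\Ad_T(w)b$ has a pole for
every non-scalar $b\in\End\, T$. A solution $R$ is called

a) irreducible, if $V(x)\otimes V(y)$ is simple for some $x,y$;

b) nondegenerate, if the module $V$ is nondegenerate;

c) primitive, if $\Sing(V)$ is not empty and the only invariant subalgebras of
$\End\, V$ are $\C$ and $\End\, V$.
\end{dfn}

Condition c) is modelled on a classical $r$-matrix which has a pole and takes
values in a simple Lie algebra. We will see that c) implies b), and b) implies
a).

\subsection{}

For lattices $\Lambda_1,\dots,\Lambda_g\subset\C$, where $g\ge 0$, let
${\cal W}(\Lambda_1,\dots,\Lambda_g)$ be the field generated over $\C$ by
$$
u,\quad e^{\alpha u},\quad \wp_j(u),\quad \wp_j'(u),\quad \zeta_j(u),\quad
\frac{\sigma_j(u-\alpha)}{\sigma_j(u)}\qquad(\alpha\in\C,\ 1\le j\le g).
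$$
Here $\wp_j,\zeta_j,\sigma_j$ are the Weierstrass functions of $\Lambda_j$.

Let $A$ be a connected commutative algebraic group. We recall two structure
theorems, due to Chevalley and Rosenlicht (see [Ro], [Br]). There is a largest
connected affine subgroup $A_\aff$, and $A/A_\aff$ is an abelian variety.
There is a smallest closed subgroup $A_\ant$ such that $A/A_\ant$ is affine.
It is connected, and every morphism from $A_\ant$ to an affine variety is
constant.

\begin{thm}
Let $R$ be an irreducible solution on $\C$. Then $R$ is a scalar multiple of
$R_A\circ\pi$, where $R_A$ is a solution on a connected commutative algebraic
group $A$, the map $\pi:\C\to A$ is a holomorphic homomorphism with Zariski
dense image, and $A/A_\aff$ is isogenous to a product of elliptic curves. The
ratios of the entries of $R$ belong to a field
${\cal W}={\cal W}(\Lambda_1,\dots,\Lambda_g)$.
\end{thm}

\begin{thm}
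Let $R$ be a nondegenerate solution on $\C$. Then $R$ is irreducible, so
Theorem 1 applies to it. Moreover there are discrete subgroups
$\Gamma_1,\dots,\Gamma_n\subset\C$ such that for every simple module $M$:

a) the ratios of the entries of $L_M$ belong to the same field ${\cal W}$;

b) for all $u$ outside a finite union of cosets of the $\Gamma_i$, the module
$V(u)\otimes M$ is simple and is isomorphic to $M\otimes V(u)$, and
$u\notin\Sing(M)$.
\end{thm}

Thus the singularities of the braiding lie over finitely many points of the
curves $\C/\Gamma_i$. Each of these curves is $\C$, $\C^*$ or an elliptic
curve.

\begin{thm}
A primitive solution on $\C$ is nondegenerate, and Theorem 2 holds for it with
a single subgroup $\Gamma$. If $\Gamma$ has rank $0$ or $1$, then a scalar
multiple of $R$ is a polynomial in $u$ and exponentials. If $\Gamma$ has rank
$2$, then one can take ${\cal W}={\cal W}(\Gamma)$.
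\end{thm}

\section{Examples}

{\bf Example 1}

\vspace{2mm}

Suppose that $R$ is rational, $R(\infty)=1$ and $V$ is simple. If
$\Ad_V(u)b$ has no poles, then it equals $1\otimes b$ by Liouville's theorem,
so $b$ is a scalar. Hence $R$ is nondegenerate. This applies to the $R$-matrix
of any non-trivial simple module over a Yangian ([Dr], [GTW]). Indeed, its
terms of order $u^{-1}$ and $u^{-2}$ recover the action of Drinfeld's
generators, so $V$ is simple in our sense.

For $R(u)=1+P/u$ the coefficients of the term of order $u^{-1}$ in
$\Ad_V(u)b$ span $[\End\, V,b]$. So an invariant subalgebra is a Lie ideal,
and this solution is primitive.

\vspace{2mm}

{\bf Example 2}

\vspace{2mm}

Suppose that $R(0)=P$, and let $S$ be a submodule of $V\otimes V$. Then
$V\otimes S$ is stable under cyclic permutations of the three factors, hence
under $GL(V)^3$. So $V\otimes V$ is simple, and $R$ is irreducible.

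Irreducibility is strictly weaker than this condition. Leclerc [Le] found
simple modules over quantum affine algebras whose tensor square is not simple,
and by [GT] such modules exist for Yangians as well. Their $R$-matrices are
nondegenerate by Example 1, but no scalar multiple of them takes the value $P$
at $0$.

\vspace{2mm}

{\bf Example 3}

\vspace{2mm}

The tensor product of two eight-vertex solutions with non-isogenous period
lattices satisfies $R(0)=P$. So several lattices can be needed in Theorem 1.

\vspace{2mm}

{\bf Example 4}

\vspace{2mm}

Let $V$ have a basis $e_i$, $i\in{\bf Z}/2{\bf Z}$, and put
$$
R(u)(e_i\otimes e_j)=f_{i-j}(u)\,e_{i+1}\otimes e_{j-1}.
$$
This is a solution for arbitrary non-zero meromorphic $f_0,f_1$. The module
$V$ is simple if $f_1/f_0$ is not constant. Hence simplicity of $V$ alone is
not enough in Theorems 1 and 2. In this example $\Ad_V(u)b$ is constant for
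diagonal $b$.

\section{Tensor products and algebraic groups}

\subsection{}

We start with some invariant theory. Fix a space $U$ and positive integers
$s,t$. A linear map $\phi:\C^s\to\C^t\otimes U$ is a representation of the
Kronecker quiver with $\dim U$ arrows. It is {\it semistable} if
$$
t\dim S'\le s\dim T'\quad\mbox{whenever}\quad\phi(S')\subset T'\otimes U.
$$
Let ${\cal R}$ be the set of semistable maps, and let
${\cal G}=GL_s\times GL_t$. If $sk=tl$ and $\lambda:U\otimes\C^k\to\C^l$ is a
linear map, then
$$
\lambda\phi:\C^s\otimes\C^k\to\C^t\otimes\C^l
$$
is a square matrix.

Consider the polynomial semi-invariants of $\phi$ whose weight is a positive
power of the character $(h,g)\mapsto(\det g)^s(\det h)^{-t}$ of ${\cal G}$. By
King's theorem [Ki], ${\cal R}$ is the complement of their common zero set,
and the quotient ${\cal R}/\!/{\cal G}$ is a projective variety. By [DW], [DZ]
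and [SV], these semi-invariants are spanned by the functions
$\det(\lambda\phi)$. We need two consequences.

(A) There is a pair $(k,l)$ such that for every $\phi\in{\cal R}$ one can find
$\lambda$ of this size with $\det(\lambda\phi)\ne 0$. Indeed, finitely many
$\lambda$ suffice. They can be brought to the same size by replacing each of
them by a direct sum of its copies.

(B) An invariant regular function on a closed ${\cal G}$-stable subvariety of
${\cal R}$ is constant on each connected component. Indeed, it descends to a
closed subvariety of ${\cal R}/\!/{\cal G}$.

\vspace{2mm}

Now let $R$ be any solution on $G$. The next lemma uses the standard
uniqueness of a maximal destabilizing subobject.

\begin{lmm}
Let $T$ be a simple module, $U$ a module and $S\subset T\otimes U$ a non-zero
submodule. Then the inclusion $S\to T\otimes U$ is semistable.
\end{lmm}

{\it Proof}. Let $s=\dim S$ and $t=\dim T$. For a subspace $T'\subset T$ put
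$$
\theta(T')=t\dim\big(S\cap(T'\otimes U)\big)-s\dim T'.
$$
We have to show that $\theta\le 0$. Since
$\theta(T'+T'')+\theta(T'\cap T'')\ge\theta(T')+\theta(T'')$, there is a
largest subspace $T_1$ on which $\theta$ attains its maximum.

Define $\tilde\theta$ on subspaces of $V\otimes T$ by the same formula, with
$V\otimes S$ in place of $S$. The largest subspace which maximizes
$\tilde\theta$ is stable under $GL(V)$, so it has the form $V\otimes T'$.
Since $\tilde\theta(V\otimes T')=N\theta(T')$, it is $V\otimes T_1$.

For general $w$ put $Y=L_T(w)^{-1}(V\otimes T_1)$. The invertible operator
$L_U(w)L_T(w)$ preserves $V\otimes S$ and maps $Y\otimes U$ onto
$V\otimes T_1\otimes U$. Hence $\tilde\theta(Y)=\tilde\theta(V\otimes T_1)$.
It follows that $Y\subset V\otimes T_1$, and the two spaces are equal by
dimension. So $T_1$ is a submodule, that is, $T_1=0$ or $T_1=T$. In both cases
$\theta(T_1)=0$. Q.E.D.

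\vspace{2mm}

The point of the following theorem is that the set $\Sigma$ does not depend on
$T$.

\begin{thm}
For every module $U$ and every $t\ge 1$ there is a closed thin subset
$\Sigma\subset G$ with the following property. Let $T$ be a simple module of
dimension $t$, and let $S\subset T\otimes U$ be a submodule. Then there is an
invariant subalgebra $B\subset\End\, T$ such that

a) $\Ad_T(w)b$ is holomorphic outside $\Sigma$ for every $b\in B$;

b) $S$ is the sum of the images of finitely many maps
$\beta_i:T\to T\otimes U$ which belong to $B\otimes U$.
\end{thm}

{\it Proof}. The case $S=0$ is trivial. There are finitely many possible values
of $s=\dim S$, so we may fix $s>0$. Choose $(k,l)$ as in (A). All maps
$\lambda,\lambda'$ below have this size.

Step 1. We construct $\Sigma$. Let $\Omega\subset G$ be the open set on which
$L_U$ is holomorphic and invertible. For $\phi\in{\cal R}$ and $w\in\Omega$
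put
$$
\phi_w=L_U(w)^{-1}\circ(1_V\otimes\phi):\
V\otimes\C^s\to V\otimes\C^t\otimes U.
$$
Let ${\cal X}\subset{\cal R}$ be the closed subvariety given by the equations
$$
\det(\lambda\phi_w)\det(\lambda'\phi)^N=\det(\lambda'\phi_w)\det(\lambda\phi)^N
\quad\mbox{for all }\lambda,\lambda'\mbox{ and all }w\in\Omega.
$$
The functions $\det(\lambda\phi_w)$ and $\det(\lambda\phi)^N$ of $\phi$ are
semi-invariants of ${\cal G}$ of the same weight. Hence ${\cal X}$ is
${\cal G}$-stable. By (A), for fixed $w$ the ratios
$$
f_\phi(w)=\frac{\det(\lambda\phi_w)}{\det(\lambda\phi)^N}
$$
glue to an invariant regular function of $\phi\in{\cal X}$. By (B), $f_\phi(w)$
depends only on $w$ and on the connected component of ${\cal X}$ containing
$\phi$. So there are only finitely many different functions $f_\phi$ on $G$.
Each of them is a polynomial in the entries of $L_U(w)^{-1}$. We define
$\Sigma$ as the union of $G\setminus\Omega$ and the zero sets of those
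$f_\phi$ which are not identically zero.

Step 2. Let $T$ and $S$ be given. Choose bases in them, and let
$\phi:S\to T\otimes U$ be the inclusion. By Lemma 2, $\phi\in{\cal R}$. Since
$L_UL_T\phi=\phi L_S$, we have
\begin{equation}\label{conj}
\phi_w=L_T(w)\,\phi\,L_S(w)^{-1}
\end{equation}
for general $w$. Therefore
$$
\det(\lambda\phi_w)=\det L_T(w)^l\,\det L_S(w)^{-k}\,\det(\lambda\phi)^N
$$
for every $\lambda$. The equations of ${\cal X}$ thus hold for general $w$, and
by continuity for all $w\in\Omega$. So $\phi\in{\cal X}$, and $f_\phi$ is not
identically zero.

Step 3. Choose $\lambda$ with $\det(\lambda\phi)\ne 0$, and put
$$
\beta=\phi\,(\lambda\phi)^{-1}:\ T\otimes\C^l\to T\otimes U\otimes\C^k.
$$
This is a $k\times l$ matrix of maps $\beta_i\in\End\, T\otimes U$. Its image
is $S\otimes\C^k$, so $S$ is the sum of the images of the $\beta_i$. Let $B$ be
the smallest unital subalgebra such that all $\beta_i$ lie in $B\otimes U$.
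Then b) holds. From (\ref{conj}) we get
\begin{equation}\label{frac}
L_T(w)\,\beta\,L_T(w)^{-1}=\phi_w\,(\lambda\phi_w)^{-1}
=L_U(w)^{-1}\beta\,\big(\lambda L_U(w)^{-1}\beta\big)^{-1}.
\end{equation}
The middle expression is holomorphic outside $\Sigma$, because there
$\det(\lambda\phi_w)=f_\phi(w)\det(\lambda\phi)^N$ does not vanish. The last
expression is a matrix over $B$, because the inverse of an invertible operator
is a polynomial in that operator. Since $\Ad_T(w)$ is a homomorphism of
algebras, these two remarks give a) and the invariance of $B$. Q.E.D.

\vspace{2mm}

If $B=\C$, then b) gives $S=T\otimes U'$, where $U'$ is a submodule by Lemma
1a). So {\it if $U$ is simple and $S$ is a proper non-zero submodule, then
$B\ne\C$}.

\subsection{}

We apply Theorem 4 to the shifts $T(x)$ of one simple module. Their singular
sets $x+\Sing(T)$ move with $x$, while $\Sigma$ stays fixed.

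\begin{cor}
Let $G=\C$, let $T$ be nondegenerate and let $U$ be simple. Then
$T(u)\otimes U$ is simple for general $u$.
\end{cor}

{\it Proof}. The sets $\Sigma$ and $\Sing(T)$ are countable. Choose $u$ such
that $u+\Sing(T)$ does not meet $\Sigma$. For any submodule of $T(u)\otimes U$
the functions $\Ad_{T(u)}(w)b$, $b\in B$, have no poles. Hence $B=\C$, and
$T(u)\otimes U$ is simple. Now use Lemma 1c). Q.E.D.

\vspace{2mm}

Let $G=A$ be algebraic, let $T$ be simple and let $U$ be any module. For a
component $D$ of $\Sing(T)$ put
$$
\Xi_D=\{x\in A:\ x+D\subset\Sigma\}.
$$
The set $\Sigma$ contains only finitely many prime divisors. Hence $\Xi_D$ is a
finite union of cosets of the stabilizer of $D$, which is a proper closed
subgroup of $A$. Let $\Xi=\Xi(T,U)$ be the union of the sets $\Xi_D$.

\begin{prp}
Let $x\notin\Xi$.

a) Every submodule of $T(x)\otimes U$ is also a submodule of $T(x+a)\otimes U$
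for all $a\in A_\ant$.

b) If $T$ is nondegenerate and $U$ is simple, then $T(x)\otimes U$ is simple.
\end{prp}

{\it Proof}. Let $S\subset T(x)\otimes U$ be a submodule, and take $B$ and
$\beta_i$ from Theorem 4. For $b\in B$ the function $\Ad_T(w-x)b$ is
holomorphic outside $\Sigma\cap(x+\Sing(T))$. This set has codimension at least
two, so the function has no poles. In case b) we get $B=\C$, and the claim
follows.

In general, a rational function without poles is constant on the cosets of
$A_\ant$. So the operators $L_T(w-x)\beta_iL_T(w-x)^{-1}$ do not change when
$x$ is replaced by $x+a$. The sum of their images is $L_T(w-x)(V\otimes S)$.
Hence condition (\ref{sub}) for $T(x)\otimes U$ is equivalent to the same
condition for $T(x+a)\otimes U$. Q.E.D.

\vspace{2mm}

The first part of the next statement needs no assumption on the solution.

\begin{cor}
Let $R$ be a solution on a simple abelian variety $A$ of dimension at least
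two. If $T$ and $U$ are simple, then the submodules of $T(x)\otimes U$ are the
same subspaces for all but finitely many $x$. If $R$ is irreducible, then it is
a scalar function times a constant matrix.
\end{cor}

{\it Proof}. Here $A_\ant=A$ and $\Xi$ is finite, which proves the first claim.
If $R$ is irreducible, then $V$ is simple by Lemma 1a), and $V(x)\otimes V$ is
simple outside a finite set. So the divisor $\Sing(V)$ is empty, and $R$
defines a morphism from $A$ to the affine variety $PGL(V\otimes V)$. Such a
morphism is constant. Q.E.D.

\subsection{}

Next we pass from $\C$ to an algebraic group. We use the following theorem of
Weil [We]. Let $X$ be an irreducible variety, and let $m$ be an associative
rational law of composition on $X$ such that $(x,y)\mapsto(m(x,y),y)$ and
$(x,y)\mapsto(x,m(x,y))$ are birational. Then $X$ is birational to a connected
algebraic group in such a way that $m$ becomes the group law.

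\begin{prp}
Let $R$ be an irreducible solution on $\C$, normalized so that one of its
entries is $1$. Then $R=R_A\circ\pi$, where $R_A$ is a solution on a connected
commutative algebraic group $A$, and $\pi:\C\to A$ is a holomorphic
homomorphism with Zariski dense image. No non-zero translation of $A$ preserves
$R_A$.
\end{prp}

{\it Proof}. Let ${\cal M}$ be the field of meromorphic functions on $\C$. For
subfields $F,F'\subset{\cal M}$ containing $\C$, let $F_uF'_v$ be the field
generated by the functions $f(u)$ and $f'(v)$ with $f\in F$, $f'\in F'$. It is
the field of fractions of $F\otimes F'$. Let $K\subset{\cal M}$ be generated
over $\C$ by the entries of $R$ and all their derivatives.

Step 1. Take points $w_i$ as in Lemma 1c) for $T=U=V$. Let $F$ be the field
generated by the entries of the matrices $R(w_i-u)$. By (\ref{ybe}), the matrix
$Y=R(u-v)$ solves the linear system
$$
Y_{23}R_{13}(w_i-v)R_{12}(w_i-u)=R_{12}(w_i-u)R_{13}(w_i-v)Y_{23}.
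$$
For any other solution $Y$, the operator $R(u-v)^{-1}Y$ commutes with a set of
generators of $\End(V\otimes V)$, so it is a scalar. Since the system is
defined over $F_uF_v$, the entries of the normalized matrix $R(u-v)$ lie in
$F_uF_v$.

Moreover $PR(v-u)PR(u-v)$ is an endomorphism of $V(u)\otimes V(v)$, hence a
scalar. So the entries of $R(-u)$ are rational functions of the entries of
$R(u)$, and $K$ is stable under $u\mapsto -u$.

Step 2. Let $f$ be an entry of $R$. By Step 1, $f(u+v)\in F_u{\cal M}_v$.
Expanding the numerator and the denominator at $v=0$, we see that the series
$\sum_nf^{(n)}(u)v^n/n!$ lies in $F((v))$. Thus $K\subset F$. A subfield of a
finitely generated field is finitely generated, so $K$ is the function field of
an irreducible variety $X$.

Step 3. We claim that $f(u+v)\in K_uK_v$ for all $f\in K$. It is enough to
consider a derivative $f$ of an entry of $R$. Then
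$f(u+v)\in{\cal M}_u{\cal M}_v$, so there is an identity
$$
f(u+v)\sum_ia_i(u)h_i(v)=\sum_ib_i(u)h_i(v),
$$
in which the $h_i$ are linearly independent over $\C$ and the $a_i$ are not all
zero. Fix the $h_i$ and expand at $v=0$. We get a homogeneous linear system for
$(a_i,b_i)$ with coefficients in $K$. It has a non-zero solution in ${\cal M}$,
hence also in $K$. In this solution the $a_i$ are not all zero, because the
$h_i$ are independent. Rewrite the new identity in terms of linearly
independent functions of $u$ belonging to $K$, and repeat the argument with $u$
and $v$ interchanged. This proves the claim.

Step 4. The homomorphism $f\mapsto f(u+v)$ defines a commutative and
associative rational law of composition on $X$. By Steps 1 and 3, the
substitutions $(u,v)\mapsto(u\pm v,v)$ are mutually inverse automorphisms of
$K_uK_v$. So Weil's theorem applies, and $K=\C(A)$ for a connected commutative
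algebraic group $A$.

The coordinates on an affine open subset of $A$ are elements of $K$. They
define a holomorphic map $\pi$ from a small punctured disc to $A$, with Zariski
dense image, such that $f(\pi(u))=f(u)$ for $f\in K$. By construction
$\pi(u+v)=\pi(u)+\pi(v)$. The formula $\pi(u)=\pi(u+v)-\pi(v)$ extends $\pi$
over $0$. The resulting local homomorphism extends to $\C$.

Let $R_A$ be the matrix $R$, regarded as a matrix over $\C(A)$. It is a
solution because $\pi(\C)$ is dense. The derivation $d/du$ of $K$ is the
invariant vector field tangent to $\pi$. Hence a translation which preserves
$R_A$ acts trivially on $K$, and must be zero. Q.E.D.

\vspace{2mm}

Since $\pi(\C)$ is dense, a module over $R_A$ and its pull-back to $\C$ have
the same submodules and the same invariant subalgebras. In particular $R_A$ is
irreducible. A function without poles on $A$ pulls back to an entire function,
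so $R_A$ is nondegenerate if $R$ is.

\subsection{}

{\it Proof of Theorem 1}. Take $A,\pi,R_A$ from Proposition 2. In Steps 1 and 2
all modules are modules over $R_A$. The module $V$ is simple by Lemma 1a).

Step 1. Every component $D$ of $\Sing(V)$ is either a coset of a connected
subgroup of codimension one, or is stable under $A_\ant$.

Indeed, if $D\subset\Xi(V,V)$, then $D$ lies in a coset of a proper connected
subgroup, and equals this coset by dimension. Otherwise a general point
$x\in D$ lies outside $\Xi(V,V)$, and $V(x)\otimes V$ is not simple. By
Proposition 1a), $V(x+a)\otimes V$ is not simple for any $a\in A_\ant$. By
Lemma 1c), the closure of $D+A_\ant$ is therefore a proper subvariety of $A$.
It is irreducible and contains $D$, so it equals $D$.

Step 2. Let $H_1,\dots,H_n$ be the connected subgroups of codimension one whose
cosets occur among the components of $\Sing(V)$. Let $H$ be the identity
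component of their intersection, with $H=A$ if $n=0$. The group $H_\ant$ lies
in $A_\ant$ and in every $H_i$. By Step 1 it preserves $\Sing(V)$. So for
$x\notin\Sing(V)$ the solution defines a morphism
$x+H_\ant\to PGL(V\otimes V)$, which must be constant. As one entry of $R_A$ is
$1$, the function $R_A$ itself is invariant under $H_\ant$. By Proposition 2,
$H_\ant=0$. Thus $H$ is affine.

Each $A/H_i$ is ${\bf G}_a$, ${\bf G}_m$ or an elliptic curve. Consider the
homomorphism from $A$ to the product of those $A/H_i$ which are elliptic
curves. Its kernel is affine, being an extension of an affine group by the
affine group $\bigcap_iH_i$. So it induces a homomorphism with finite kernel
from $Q=A/A_\aff$ to a product of elliptic curves. By Poincar\'e's
reducibility theorem, $Q$ is isogenous to a product of elliptic curves.

Step 3. It remains to describe the functions $f\circ\pi$ for $f\in\C(A)$.
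Choose elliptic curves $E_1,\dots,E_g\subset Q$ such that the addition map
$\prod_jE_j\to Q$ is an isogeny. Let $A_j\subset A$ be the preimage of $E_j$.
The addition map
$$
\tilde A=A_\aff\times A_1\times\dots\times A_g\to A
$$
is surjective, so $\pi$ lifts to a homomorphism $\tilde\pi:\C\to\tilde A$. The
group $A_\aff$ is a product of copies of ${\bf G}_m$ and ${\bf G}_a$. Hence
$A_j$ is a fibre product over $E_j$ of extensions of $E_j$ by these two groups.

We use the classical description of such extensions (see [Wa] and Serre's
appendix to it). Over the complement of a finite subset of $\C/\Lambda$, an
extension of this curve by ${\bf G}_m$ (respectively ${\bf G}_a$) is embedded
in affine space by the functions $\wp(z)$, $\wp'(z)$ and
$$
e^y\,\frac{\sigma(z-\alpha)}{\sigma(z)}\qquad
(\mbox{respectively }\ y+\alpha\zeta(z)).
$$
Here $\alpha$ is a constant, and $z,y$ are linear coordinates on the Lie
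algebra, with $z$ coming from the curve. Together with the standard coordinates
on $A_\aff$, these functions embed an open subset of $\tilde A$ in affine
space.

Along $\tilde\pi$ all linear coordinates are multiples of $u$. Each coordinate
$z$ is a non-zero multiple, because $\pi(\C)$ is dense. So $\tilde\pi(u)$ lies
in our open subset for general $u$. After rescaling the lattices, all the
embedding functions restrict to elements of one field
${\cal W}={\cal W}(\Lambda_1,\dots,\Lambda_g)$. Any $f\in\C(A)$ is holomorphic
at $\pi(u_0)$ for general $u_0$. Its pull-back to $\tilde A$ is then a ratio of
polynomials in the embedding functions, whose denominator does not vanish at
$\tilde\pi(u_0)$. Hence $f\circ\pi\in{\cal W}$. Q.E.D.

\vspace{2mm}

{\it Proof of Theorem 2}. By Corollary 1, $R$ is irreducible. We keep the
notation of the previous proof. The solution $R_A$ is nondegenerate. By
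Proposition 1b), every component of $\Sing(V)\subset A$ lies in $\Xi(V,V)$. So
it is a coset of one of the $H_i$, and its stabilizer is $H_i$. Put
$\Gamma_i=\pi^{-1}(H_i)$. The homomorphism $\C\to A/H_i$ is non-trivial, so
$\Gamma_i$ is discrete and $A/H_i=\C/\Gamma_i$.

Let $M$ be a simple module over $R$. By Corollary 1, $V(u)\otimes M$ is simple
for general $u$. Take points $w_i$ as in Lemma 1c), with $y_0=0$. By
(\ref{rll}), the matrix $Y=L_M(u)$ solves the linear system
$$
Y_{23}\,L_M(w_i)_{13}\,R_{12}(w_i-u)=R_{12}(w_i-u)\,L_M(w_i)_{13}\,Y_{23},
$$
and as before it spans the space of solutions. The entries of $R(w_i-u)$ are
pull-backs of rational functions on $A$. Hence the same is true for the ratios
of the entries of $L_M$. This proves a).

After rescaling $L_M$, we can thus regard $M$ as the pull-back of a simple
module over $R_A$. The set $\Xi(V,M)$ is a finite union of cosets of the $H_i$.
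Its preimage in $\C$ is a finite union of cosets of the $\Gamma_i$. For $u$
outside this preimage, $V(u)\otimes M$ is simple by Proposition 1b). Some
scalar multiple of $L_M$ is holomorphic and non-zero at $u$. By Lemma 1b) its
value gives a non-zero morphism $V(u)\otimes M\to M\otimes V(u)$, which must be
an isomorphism. This proves b). Q.E.D.

\subsection{}

For primitive solutions we need one more lemma.

\begin{lmm}
Let $R$ be a solution on $G$.

a) If $V$ is simple and $D$ is a component of $\Sing(V)$, then $\Ad_V(w)b$ has
a pole along $D$ for some $b\in\End\, V$.

b) If $R$ is primitive, then it is nondegenerate.
\end{lmm}

{\it Proof}. a) Suppose that there is no such $b$. Let $x$ be a general point
of $D$, and let $r$ be the non-zero, non-invertible value at $x$ of a scalar
multiple of $R$. Then $r(1\otimes b)=(\Ad_V(x)b)\,r$ for all $b$. So $\ker r$
is stable under $1\otimes\End\, V$, that is, $\ker r=V'\otimes V$ with
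$0\ne V'\ne V$. By Lemma 1a), b), $V'$ is a submodule of $V(x)$. This is a
contradiction.

b) The operators preserving a submodule of $V$ form an invariant subalgebra, so
$V$ is simple. Let $B_0$ be the algebra of all $b$ for which $\Ad_V(w)b$ has no
poles. Conjugating $1\otimes 1\otimes b$ by both sides of (\ref{ybe}), we get
$$
R_{13}(u)\,(\Ad_V(v)b)_{23}\,R_{13}(u)^{-1}=C\,(\Ad_V(u)b)_{13}\,C^{-1},
$$
where $C=R_{12}(u-v)^{-1}R_{23}(v)$. Let $b\in B_0$ and $u_0\in G$. For general
$v$ the right side is holomorphic at $u=u_0$. Hence the coefficients of
$\Ad_V(v)b$ lie in the subspace of those $b'$ for which $\Ad_V(u)b'$ is
holomorphic at $u_0$. By continuity this holds for all $v$ at which they are
defined. Since $u_0$ is arbitrary, $B_0$ is invariant. By a),
$B_0\ne\End\, V$. So $B_0=\C$. Q.E.D.

\vspace{2mm}

{\it Proof of Theorem 3}. By Lemma 3b), Theorem 2 applies. We work over $A$.
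Let $D$ and $D'$ be components of $\Sing(V)$. They are cosets of some $H_i$ and
$H_j$. For general $x\in D$ the module $V(x)\otimes V$ has a proper non-zero
submodule. The corresponding algebra $B$ of Theorem 4 is invariant and is not
$\C$, so $B=\End\, V$. By Theorem 4a) and Lemma 3a), $x+D'\subset\Sigma$. Thus
$D$ lies in $\Xi_{D'}$, which is a finite union of cosets of $H_j$. Therefore
$H_i=H_j$.

So there is only one subgroup $H_1=H$. It is affine by Step 2 of the proof of
Theorem 1, and $A/H=\C/\Gamma$. If $\Gamma$ has rank at most one, then $A$ is
affine. After clearing denominators, the entries of $R_A$ are regular functions
on a product of copies of ${\bf G}_m$ and ${\bf G}_a$. They pull back to
polynomials in $u$ and exponentials. If $\Gamma$ has rank two, then $A_\aff=H$,
and Step 3 of the proof of Theorem 1 gives the field ${\cal W}(\Gamma)$. Q.E.D.

\vspace{2mm}

Our theorems determine the functions that can occur in a solution and the
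shape of its singular set. They do not classify the solutions. In the classical
case, Belavin and Drinfeld also remove the superfluous exponential and
polynomial factors by a gauge transformation. We have not proved the quantum
analogue of this step, which leads to the following question.

\vspace{2mm}

{\bf Question} Let $R$ be primitive, and let $\gamma$ belong to the group
$\Gamma$ constructed above. Is $V(\gamma)$ isomorphic to the tensor product of
$V$ with a one-dimensional module?

\vspace{10mm}

{\bf References}

\vspace{3mm}

\begingroup
\setlength{\parindent}{0pt}
\setlength{\parskip}{2mm}

[Ab] R. Abedin, Geometrization of solutions of the generalized classical
Yang--Baxter equation and a new proof of the Belavin--Drinfeld trichotomy,
arXiv:2107.10722.

[BD] A. Belavin, V. Drinfeld, Solutions of the classical Yang--Baxter equation
for simple Lie algebras, Funct. Anal. Appl., 16(1982), 159--180.

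[Br] M. Brion, Anti-affine algebraic groups, J. Algebra, 321(2009), 934--952.

[ChP] V. Chari, A. Pressley, Quantum affine algebras, Comm. Math. Phys.,
142(1991), 261--283.

[Dr] V. Drinfeld, Hopf algebras and the quantum Yang--Baxter equation, Soviet
Math. Dokl., 32(1985), 254--258.

[DW] H. Derksen, J. Weyman, Semi-invariants of quivers and saturation for
Littlewood--Richardson coefficients, J. Amer. Math. Soc., 13(2000), 467--479.

[DZ] M. Domokos, A. Zubkov, Semi-invariants of quivers as determinants,
Transform. Groups, 6(2001), 9--24.

[GT] S. Gautam, V. Toledano Laredo, Yangians, quantum loop algebras, and
abelian difference equations, J. Amer. Math. Soc., 29(2016), 775--824.

[GTW] S. Gautam, V. Toledano Laredo, C. Wendlandt, The meromorphic $R$-matrix
of the Yangian, arXiv:1907.03525.

[Ki] A. King, Moduli of representations of finite-dimensional algebras, Quart.
J. Math., 45(1994), 515--530.

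[Kr] I. Krichever, Baxter's equations and algebraic geometry, Funct. Anal.
Appl., 15(1981), 92--103.

[KS] D. Kazhdan, Y. Soibelman, Representations of quantum affine algebras,
Selecta Math., New Series, 1(1995), 537--595.

[Le] B. Leclerc, Imaginary vectors in the dual canonical basis of
$U_q(\mathfrak n)$, Transform. Groups, 8(2003), 95--104.

[LP] M. de Leeuw, V. Posch, All $4\times 4$ solutions of the quantum
Yang--Baxter equation, arXiv:2411.18685.

[Ma] J.-M. Maillard, Automorphisms of algebraic varieties and Yang--Baxter
equations, J. Math. Phys., 27(1986), 2776--2781.

[Ri] J. Ritt, Meromorphic functions with addition or multiplication theorems,
Trans. Amer. Math. Soc., 29(1927), 341--360.

[Ro] M. Rosenlicht, Some basic theorems on algebraic groups, Amer. J. Math.,
78(1956), 401--443.

[So1] Y. Soibelman, Meromorphic tensor categories, q-alg/9709030.

[So2] Y. Soibelman, Meromorphic braided category arising in quantum affine
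algebras, arXiv preprint, January 1999.

[SSI] M. Sanatani, N. Shiraishi, F. Ishii, A simple necessary and sufficient
condition for Yang--Baxter integrability, arXiv:2607.29660.

[SV] A. Schofield, M. Van den Bergh, Semi-invariants of quivers for arbitrary
dimension vectors, Indag. Math., 12(2001), 125--138.

[Wa] M. Waldschmidt, Nombres transcendants et groupes alg\'ebriques, with
appendices by D. Bertrand and J.-P. Serre, Ast\'erisque, 69--70(1979).

[We] A. Weil, On algebraic groups of transformations, Amer. J. Math., 77(1955),
355--391.

\endgroup

\end{document}
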